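\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{subproof}{\begin{proof}[Subproof]}{\end{proof}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mac}{\mathcal}
\renewcommand{\subset}{\subseteq}
\renewcommand{\supset}{\supseteq}

\begin{document}
\title{Nearly optimal high-chromatic complete pairs in $P_5$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nguyen proved that every graph $G$ with clique number $w\ge2$ and no induced five-vertex path has a complete pair $(A,B)$ with $\chi(A)\ge w^{-b}\chi(G)$ and $\chi(B)=\Omega(\chi(G))$, where $b$ is a large constant. We nearly determine the best exponent. Keeping $\chi(B)=\Omega(\chi(G))$, we obtain:
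\begin{itemize}
\item $\chi(A)=\Omega(w^{-10/9}\chi(G))$ for every such $G$, whereas no exponent below $1$ is possible;
\item $\chi(A)=\Omega(w^{-1}\chi(G))$ whenever $\chi(G)\le w^{5/3}$, which is tight for some graphs in this range.
\end{itemize}
Bounding $\chi(G)$ by a function of $w$ cannot by itself give an exponent below $2$. Our proof works with the modular decompositions of nonneighbourhoods, and does not use the Erd\H os--Hajnal property of the five-vertex path.
\end{abstract}
\maketitle

\section{Introduction}
Graphs here are finite and have no loops or parallel edges. We write $\chi(G)$ and $\omega(G)$ for the chromatic number and the clique number of $G$. For $X\subset V(G)$, the same parameters of the induced subgraph $G[X]$ are written $\chi(X)$ and $\omega(X)$. A pair $(A,B)$ of disjoint vertex sets is {\em complete} if each vertex of $A$ is adjacent to each vertex of $B$, {\em anticomplete} if no edge joins $A$ to $B$, and {\em pure} in either case. A graph is {\em $P_t$-free} if none of its induced subgraphs is a path on $t$ vertices. Logarithms have base two.

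Gy\'arf\'as~\cite{Gy} showed that the chromatic number of a $P_5$-free graph is at most exponential in its clique number $w$, and asked for the true order of growth. Scott, Seymour, and Spirkl~\cite{SSS} obtained the bound $w^{\log w}$. Nguyen~\cite{N1} lowered it to $w^{O(\log w/\log\log w)}$ by proving the following structural result.

\begin{theorem}[Nguyen]\label{thm:old}
For some constant $b$, each $P_5$-free graph $G$ with $\omega(G)=w\ge2$ has a complete pair $(A,B)$ such that $\chi(A)\ge w^{-b}\chi(G)$ and $\chi(B)\ge2^{-b}\chi(G)$.
\end{theorem}

Nguyen~\cite{N2} later proved a polynomial bound $\chi(G)\le w^d$. Huang and Zhou~\cite{HZ} extended this to $P_7$-free graphs, and a quadratic bound for $P_5$-free graphs with no induced five-cycle appears in~\cite{C5}. Such bounds bear on Theorem~\ref{thm:old} through the Gy\'arf\'as path argument (see~\cite[Theorem~4.1]{N1}):
\begin{equation}\label{eq:gy}
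\text{each $P_5$-free graph $G$ with an edge has a vertex $v$ with }\chi(N(v))\ge\chi(G)/3.
\end{equation}
Thus $\chi(G)\le w^d$ gives exponent $d$ in Theorem~\ref{thm:old}, with $A$ a single vertex. This route cannot pass below $2$, because the complements of Kim's triangle-free graphs~\cite{Kim} are $P_5$-free and have chromatic number $\Omega(w^2/\log w)$. Our main result goes well below that barrier.

\begin{theorem}\label{thm:main}
Let $c:=2^{-33}$. Every $P_5$-free graph $G$ with clique number $w\ge2$ has a complete pair $(A,B)$ with
\[\chi(A)\ge c\cdot\min\left(\frac{\chi(G)}{w},\ \frac{\chi(G)^{2/3}}{w^{4/9}}\right)\qquad\text{and}\qquad\chi(B)\ge c\cdot\chi(G).\]
In particular $\chi(A)\ge cw^{-10/9}\chi(G)$; and if $\chi(G)\le w^{5/3}$ then $\chi(A)\ge cw^{-1}\chi(G)$.
\end{theorem}

The last bound cannot be improved beyond the constant.

\begin{proposition}\label{prop:lower}
There are $P_5$-free graphs $G$ with arbitrarily large clique number $w$ and $\chi(G)=\Theta(w^{3/2})$, in which every complete pair $(A,B)$ satisfies $\chi(A)\chi(B)=O(\chi(G)^2/w)$.
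\end{proposition}
\begin{proof}
For infinitely many $n$, Alon~\cite{Alon} constructed a triangle-free $d$-regular graph on $n$ vertices with $d=\Theta(n^{2/3})$, whose nontrivial eigenvalues have absolute value at most some $\lambda=O(n^{1/3})$. By the expander mixing lemma, two vertex sets $X,Y$ with no edge from one to the other satisfy $|X||Y|\le(\lambda n/d)^2=O(n^{4/3})$. The complement $G$ has no stable set of size three, so it is $P_5$-free and $\chi(G)=\Theta(n)$. Also $d\le w\le\lambda n/d$, so $w=\Theta(n^{2/3})$. Each complete pair in $G$ therefore has $|A||B|=O(\chi(G)^2/w)$.
\end{proof}

We have not been able to reach exponent $1$ when $\chi(G)>w^{5/3}$, and leave this open.

\begin{conjecture}\label{conj}
For some $c>0$, every $P_5$-free graph $G$ with an edge has a complete pair $(A,B)$ with $\chi(A)\ge c\cdot\chi(G)/\omega(G)$ and $\chi(B)\ge c\cdot\chi(G)$.
\end{conjecture}

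The proof of Theorem~\ref{thm:main} has three ingredients. The first is an explicit form of the polynomial bound of~\cite{N2}. Our argument needs the exponent to be exactly two, so we prove it here.

\begin{theorem}\label{thm:quad}
Every $P_5$-free graph $G$ satisfies $\chi(G)\le\omega(G)^2$.
\end{theorem}

Following~\cite{N1}, call $G$ {\em $\eps$-colourful} if the nonneighbours of each vertex induce a subgraph with chromatic number less than $\eps\cdot\chi(G)$. The second ingredient is a version of~\cite[Lemma~4.3]{N1} with exponent $1$, and reduces the problem to colourful graphs. The third treats those graphs.

\begin{lemma}\label{lem:reduce}
Let $\eps\in(0,\frac12)$ and $\eta:=2^{-8}\eps^2$, and let $p,w\ge1$ be integers. Every $P_5$-free graph $G$ with $\omega(G)\le w$ and $\chi(G)\ge pw/\eta$ contains either:
\begin{itemize}
\item an $\eps$-colourful induced subgraph with chromatic number at least $\eta\cdot\chi(G)$; or
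\item a complete pair $(A,B)$ with $\chi(A)\ge p$ and $\chi(B)\ge\eta\cdot\chi(G)$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:dense}
Let $p,w\ge2$ be integers, and let $F$ be a $\frac1{16}$-colourful $P_5$-free graph with $\omega(F)\le w$ and $\chi(F)\ge2^{16}\max(pw,p^{3/2}w^{2/3})$. Then $F$ has a complete pair $(A,B)$ with $\chi(A)\ge p$ and $\chi(B)\ge\chi(F)/8$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming the three ingredients]
Let $q$ be the claimed lower bound on $\chi(A)$. If $q\le1$ then \eqref{eq:gy} suffices. Otherwise $p:=\lceil q\rceil$ lies in $[2,2q]$, and so $\chi(G)\ge2^{32}\max(pw,p^{3/2}w^{2/3})$. Apply Lemma~\ref{lem:reduce} with $\eps=\frac1{16}$, so that $\eta=2^{-16}$. Its second outcome is the required pair, and in its first outcome Lemma~\ref{lem:dense} supplies one. Finally, $\chi(G)^{2/3}w^{-4/9}$ is at least $w^{-10/9}\chi(G)$ since $\chi(G)\le w^2$, and is at least $w^{-1}\chi(G)$ if $\chi(G)\le w^{5/3}$. This proves Theorem~\ref{thm:main}.
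\end{proof}

Section~\ref{sec:modules} collects what we need about modules. Theorem~\ref{thm:quad} is proved in Section~\ref{sec:quad}, and Lemmas~\ref{lem:reduce} and~\ref{lem:dense} in Section~\ref{sec:pairs}.

\section{Modules in nonneighbourhoods}\label{sec:modules}
\subsection{Basic facts}
A nonempty vertex set is {\em connected} if it induces a connected graph, and {\em anticonnected} if it does so in the complement. We identify components with their vertex sets. For a vertex set $X$, the vertices outside $X$ are divided into the set $N(X)$ of those with a neighbour in $X$ and the set $M(X)$ of those with none; we write $N(v)$ and $M(v)$ when $X=\{v\}$. A vertex outside $X$ is {\em mixed} on $X$ if it has both a neighbour and a nonneighbour there. A {\em module} is a nonempty set on which no vertex is mixed. By a module of a set $Y$ we mean a module of the subgraph induced on $Y$. The next lemma is folklore.

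\begin{lemma}\label{lem:basic}
In a $P_5$-free graph:
\begin{enumerate}[label={\upshape(\roman*)}]
\item no vertex is mixed on both of two anticomplete connected sets;
\item if $uv$ is an edge, then each component of $M(u)\cap M(v)$ is a module of $M(v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A vertex $x$ mixed on a connected set starts an induced path $x\text-y\text-z$ with $y,z$ in that set. In (i), two such paths would form an induced $P_5$. In (ii), a vertex $x\in M(v)$ mixed on the component is adjacent to $u$, and then $v\text-u\text-x\text-y\text-z$ is induced.
\end{proof}

A module is {\em strong} if every module meeting it contains it or is contained in it. Call a module {\em solid} if it is both connected and anticonnected; single vertices are solid. We use the following standard parts of Gallai's theory~\cite{Gal} (see~\cite{HP}).
\begin{itemize}
\item Two disjoint modules form a pure pair. So a partition into modules has a {\em quotient} graph on its parts, isomorphic to an induced subgraph.
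\item The strong modules form a tree under inclusion, whose root is the whole vertex set and whose leaves are the vertices. A strong module $S$ with $|S|\ge2$ is {\em parallel} (its children are its components), {\em series} (its children are the components of its complement), or solid. In the last case $S$ contains an induced $P_4$, and each module properly contained in $S$ lies in a child of $S$.
\item Solid modules are strong.
\item If $X$ is a module of $H$, then a proper subset of $X$ is a module (respectively, a strong module) of $H$ exactly when it is one of $H[X]$.
\end{itemize}
Strong modules were also combined with Lemma~\ref{lem:basic}(ii), in a slightly more general form, by Huang and Zhou~\cite{HZ}.

\begin{lemma}\label{lem:quotient}
Let $Q$ be the quotient of a partition of a graph $H$ into solid modules. Let $\mac C$ be a family of pairwise anticomplete modules of $H$, none of which contains a solid module that properly contains a part. Then the parts meeting $\bigcup\mac C$ induce a subgraph of $Q$ whose components are $P_4$-free modules of $Q$.
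\end{lemma}
\begin{proof}
If adjacent parts meet $C,C'\in\mac C$ respectively, then $C=C'$. A module meeting two parts is a union of parts, since parts are strong. So each component with at least two parts is a component of the set of parts contained in a single $C\in\mac C$, and hence is a module of $Q$. If four of these parts induce a $P_4$, then their union is connected and anticonnected. The smallest module containing this union is then solid and lies in $C$, a contradiction.
\end{proof}

\subsection{A Hall-type lemma}
A {\em weighting} of a graph assigns a nonnegative integer to each vertex, and the weight of a set is the sum of the weights of its vertices. The empty set counts as a clique.

\begin{lemma}\label{lem:hall}
Let $Q$ be a graph with a weighting $a$ and a finite list $L(x)$ at each vertex $x$, and let $d\ge0$. Suppose that:
\begin{itemize}
\item for each $j$, every component of $\{x:j\in L(x)\}$ is a $P_4$-free module of $Q$; and
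\item $a(R)\le d+|\bigcup_{x\in R}L(x)|$ for every clique $R$.
\end{itemize}
Then there are sets $I(x)\subset L(x)$ with $|I(x)|\le a(x)$, disjoint for adjacent vertices, such that every clique has weight at most $d$ under the {\em residual} weighting $a(x)-|I(x)|$.
\end{lemma}
\begin{proof}
By giving $j$ a different name on each component, we may assume that each set $C_j:=\{x:j\in L(x)\}$ is connected. We use induction on the number of vertices; the case of at most one vertex is clear. Let $S$ be a minimal strong module with $|S|\ge2$. Its children are single vertices, so $S$ is a clique, a stable set, or solid. For $R\subset S$, let $L_0(R)$ be the set of those $j$ for which $C_j$ meets $R$ and is a proper subset of $S$. Let $s$ be the maximum of $a(R)-|L_0(R)|$ over the cliques $R\subset S$.

We first distribute elements of $L_0(S)$ so that each clique in $S$ has residual weight at most $s$. If $S$ is a clique, this is the defect form of Hall's theorem. Otherwise each $j\in L_0(S)$ is in only one list, and we give every vertex as many elements as it can take.

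Now discard $L_0(S)$, delete all of $S$ except one vertex $z$, and give $z$ weight $s$. Every remaining $C_j$ that met $S$ contained $S$. Both hypotheses still hold; for the second, replace $z$ by a clique attaining $s$. Apply the induction hypothesis. If $I(z)\ne\emptyset$ then $S$ lies in some $C_j$, so $S$ is $P_4$-free and hence a clique or a stable set. In all cases we can therefore distribute $I(z)$ within $S$ so that each clique in $S$ has residual weight at most $s-|I(z)|$. This proves Lemma~\ref{lem:hall}.
\end{proof}

\section{Colouring with pairs from a clique}\label{sec:quad}
We prove Theorem~\ref{thm:quad} in a weighted form; take all weights equal to one to recover it. As in Wagon's argument~\cite{Wag} for graphs with no induced two-edge matching, each vertex is coloured with pairs of its nonneighbours in a maximum clique. Modules are replaced by weighted vertices, in the spirit of~\cite{CPST}.

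\begin{theorem}\label{thm:weighted}
Let $G$ be a $P_5$-free graph with a weighting $a$ in which every clique has weight at most $w$. Then, from a set of $w^2$ colours, one can give each vertex $v$ a set of $a(v)^2$ colours so that adjacent vertices get disjoint sets.
\end{theorem}
\begin{proof}
We use induction on $|V(G)|$. We may assume that all weights are positive and that some clique $K_0$ has weight $w>0$. Let $K$ be a $w$-element set consisting of $a(k)$ copies of each $k\in K_0$; we treat a copy as the vertex it represents. The colours will be the elements of $K\times K$.

For $X\subset V(G)\setminus K_0$, let $T(X)$ be the set of $k\in K$ with no neighbour in $X$, and $T^+(X)$ the set of $k\in K$ with a nonneighbour in $X$. The maximality of $K_0$ gives
\begin{equation}\label{eq:hall}
a(R)\le|T^+(R)|\qquad\text{for every clique }R\subset V(G)\setminus K_0.
\end{equation}
A {\em node} is a solid module of $M(k)$ for some $k\in K$. By \eqref{eq:hall}, each vertex outside $K_0$ is a node. A node $X$ arising from $k$ is also a module of $M(k')$ for every $k'\in T(X)$, because by Lemma~\ref{lem:basic}(ii) no vertex of $M(k')\setminus M(k)$ is mixed on $X$. Hence all nodes contained in a given $M(k)$ are strong modules of it. The maximal ones, which we call the {\em $k$-roots}, partition $M(k)$. Likewise a node $P$ with $|P|\ge2$ is partitioned by its {\em branches}, the maximal nodes properly contained in $P$.

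For a node $X$, define
\[b(X):=\max\{a(R)-|T^+(R)\setminus T(X)|:\ R\subset X\text{ is a clique}\}.\]
Then $b(\{v\})=a(v)$, and $0\le b(X)\le|T(X)|$ by \eqref{eq:hall}.

\begin{claim}\label{claim:alloc}
The following choices are possible.
\begin{itemize}
\item For each $k\in K$, a set $I_k(X)\subset T(X)$ of size $b(X)$ for every $k$-root $X$, disjoint for adjacent $k$-roots.
\item For each node $P$ with $|P|\ge2$, a set $I_P(X)\subset T(X)\setminus T(P)$ for every branch $X$, disjoint for adjacent branches, such that the weights $d_P(X):=b(X)-|I_P(X)|$ are nonnegative and total at most $b(P)$ on each clique of branches.
\end{itemize}
\end{claim}
\begin{subproof}
Let $X_1,\ldots,X_m$ be pairwise complete nodes, let $R_i\subset X_i$ attain $b(X_i)$, and put $R:=\bigcup R_i$ and $U:=\bigcup T(X_i)$. Then
\[\textstyle\sum_i b(X_i)\le a(R)-|T^+(R)\setminus U|.\]
By \eqref{eq:hall} this is at most $|U|$. If all $X_i$ lie in a node $P$, it is also at most $b(P)+|U\setminus T(P)|$.

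We apply Lemma~\ref{lem:hall} to the quotient on the $k$-roots, with lists $T(X)$ and $d=0$; and to the quotient on the branches of $P$, with lists $T(X)\setminus T(P)$ and $d=b(P)$. Only its first hypothesis remains to be checked. In the case of $P$, fix some $k\in T(P)$. Given a list element $k'$, let $\mac C$ be the family of components of $M(k)\cap M(k')$ that contain a part of the partition. These are modules of $M(k)$. In the case of $P$ they are proper subsets of $P$, since $P$ is strong and $k'\notin T(P)$. The parts meeting them are exactly those whose list contains $k'$. By the maximality of roots and branches, Lemma~\ref{lem:quotient} applies. This proves Claim~\ref{claim:alloc}.
\end{subproof}

Taking the nodes in nonincreasing order of size, we define sets $\varphi(X)\subset T(X)\times T(X)$ with $|\varphi(X)|\ge b(X)^2$. Once $\varphi(P)$ is defined and $|P|\ge2$, the induction hypothesis, applied to the quotient on the branches of $P$ with weighting $d_P$, gives sets $\varphi_P(X)\subset\varphi(P)$ of size $d_P(X)^2$ that are disjoint for adjacent branches. Let $\varphi(X)$ be the union of:
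\begin{itemize}
\item $\{k\}\times I_k(X)$, for each $k$ such that $X$ is a $k$-root; and
\item $(T(P)\times I_P(X))\cup\varphi_P(X)$, for each node $P$ having $X$ as a branch.
\end{itemize}

To check the size, let $P_1,\ldots,P_m$ be the nodes having $X$ as a branch. Each $k\in T(X)$ either has $X$ as a $k$-root or lies in exactly one $T(P_i)$, and not both; so the sets above are pairwise disjoint. Write $b:=b(X)$, $t:=|T(X)|$, $d_i:=d_{P_i}(X)$, and $e_i:=|T(P_i)|-d_i$. Then
\[|\varphi(X)|=b\Bigl(t-\sum_i(d_i+e_i)\Bigr)+\sum_i\bigl((d_i+e_i)(b-d_i)+d_i^2\bigr)=bt-\sum_id_ie_i.\]
Here $0\le d_i\le b$. Also $e_i\ge0$ since $d_i\le b(P_i)\le|T(P_i)|$, and $e_i\le t-b$ since $b-d_i=|I_{P_i}(X)|\le t-|T(P_i)|$. As $\sum(d_i+e_i)\le t$, either $\sum d_i\le b$ or $\sum e_i\le t-b$. In both cases $\sum d_ie_i\le b(t-b)$, and so $|\varphi(X)|\ge b^2$.

Colour each $v\notin K_0$ from $\varphi(\{v\})$, and give each vertex of $K_0$ all ordered pairs of its own copies. No edge meeting $K_0$ has a conflict. Suppose that adjacent $u,v\notin K_0$ share a colour $(k,k')$. They lie in one component $C$ of $M(k)\cap M(k')$, which is a module of $M(k)$. Let $X$ be the largest node in $M(k)$ containing $u$ but not $v$, and define $X'$ with $u,v$ exchanged. These are adjacent $k$-roots, or adjacent branches of one node in $M(k)$. Being strong, they lie in $C$. So $k,k'\in T(P)$ for every node $P\subset X$, and by the definition of $\varphi$ the colour $(k,k')$ was passed down to $u$ from $\varphi(X)$. Similarly $(k,k')\in\varphi(X')$. But $\varphi(X)$ and $\varphi(X')$ share no colour with first coordinate $k$, by construction. This proves Theorem~\ref{thm:weighted}.
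\end{proof}

\section{Polynomial versus linear complete pairs}\label{sec:pairs}
\subsection{Reducing to colourful graphs}
We use the following result from~\cite[Lemma~2.6]{N2}, where $\eps$-colourful graphs are called $(\eps,\chi)$-dense.

\begin{lemma}[Nguyen]\label{lem:nguyen}
Let $\eps\in(0,\frac12)$ and $\delta:=2^{-7}\eps^2$. Every $P_5$-free graph $G$ has a pure pair $(A,B)$ with $\chi(A),\chi(B)\ge\delta\cdot\chi(G)$, or an $\eps$-colourful induced subgraph with chromatic number at least $\delta\cdot\chi(G)$.
\end{lemma}

Our task is to exclude the anticomplete pair. The structure we find resembles the terminal partitions of~\cite{N1}, from which we borrow the clique of private neighbours. We lose only one factor of $w$ because the cost of each cutset is charged in proportion to its chromatic number.

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
Let $T:=\chi(G)$, and assume that the second outcome fails. We have $T\ge16pw$, so $p\le w$ by Theorem~\ref{thm:quad}. Among the complete pairs $(A,B)$ with $\chi(A)<p$ and $\chi(B)\ge T-4w\chi(A)$, allowing $A=\emptyset$, choose one with $\chi(A)$ maximum. We may assume that $F:=G[B]$ is connected, and from now on we work in $F$. Note that $\chi(F)\ge3T/4$. If $(X,Y)$ is a complete pair with $X\ne\emptyset$ and $\chi(Y)\ge\eta T$, then considering $(A\cup X,Y)$ shows that
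\begin{equation}\label{eq:control}
\chi(X)<p\qquad\text{and}\qquad\chi(Y)<\chi(F)-4w\chi(X).
\end{equation}

Call a connected set {\em large} if its chromatic number is at least $\eta T$, and {\em huge} if its chromatic number is at least $\chi(F)-4w$. Huge sets are large, so by \eqref{eq:control} no vertex is complete to one. Deleting a set with chromatic number at most $2p$ leaves a huge component.

Let $Q$ be huge and let $D$ be a component of $M(Q)$. The set $N(D)$ is nonempty. Each of its vertices is mixed on $Q$, and so is complete to $D$ by Lemma~\ref{lem:basic}(i). In particular, no two huge sets are anticomplete. If $D$ is large we call it a {\em lobe}; then \eqref{eq:control} applies to $(N(D),D)$.

\begin{claim}\label{claim:lobes}
Distinct lobes $D,D'$ are anticomplete, and $N(D)\setminus N(D')$ is complete to $N(D')\setminus N(D)$.
\end{claim}
\begin{subproof}
Let $Q^*$ be a huge component of $F\setminus(N(D)\cup N(D'))$, and let $Q_D$ be the unique huge component of $F\setminus N(D)$. Then $Q_D$ is anticomplete to $D$, and contains both $Q^*$ and the huge set defining $D$. So each $x\in N(D)$ has a neighbour in $Q_D$. Suppose that $x$ has none in $Q^*$, and take $d\in D$. The component of $M(d)\cap M(x)$ containing $Q^*$ is a module of $M(d)$ which meets $Q_D$ without containing it. Some vertex of $Q_D$ is then complete to $Q^*$, which is impossible.

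Thus $N(D)\subset N(Q^*)$, and $D$ is a component of $M(Q^*)$. The same holds for $D'$, so $D$ and $D'$ are anticomplete. If $x\in N(D)\setminus N(D')$ and $x'\in N(D')\setminus N(D)$ were nonadjacent, we could join them by an induced path with interior in $Q^*$ and add a vertex from each of $D,D'$. This would give an induced path on at least five vertices, and so Claim~\ref{claim:lobes} follows.
\end{subproof}

Let $F'$ be obtained from $F$ by deleting all lobes.

\begin{claim}\label{claim:rest}
$\chi(F')\ge T/2$, and $F'$ does not contain two anticomplete large sets.
\end{claim}
\begin{subproof}
For $0\le i\le\lceil\log p\rceil$, let $Z_i$ be the union of the sets $N(D)$ over the lobes $D$ with $\chi(N(D))\le2^i$. In a minimal subfamily with union $Z_i$, each set has a vertex belonging to no other. By Claim~\ref{claim:lobes} these vertices form a clique, so $\chi(Z_i)\le2^iw$. Colour $Z_0,Z_1\setminus Z_0,\ldots$ with disjoint palettes of sizes $w,2w,\ldots$. This uses at most $4pw$ colours in all, and at most $4w\chi(N(D))$ colours on each $N(D)$. If $\chi(F')<T/2$, the colouring extends to $F'$ with fewer than $3T/4$ colours, and so with at most $\chi(F)-1$. By \eqref{eq:control} it then extends to every lobe within $\chi(F)-1$ colours, a contradiction.

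Now take two anticomplete large sets in $F$, a minimal set $S$ separating them, and the components $D_1,D_2$ of $F\setminus S$ containing them. Each vertex of $S$ has neighbours in both $D_1$ and $D_2$, so is complete to one of them. Hence $\chi(S)<2p$ by \eqref{eq:control}, and $F\setminus S$ has a huge component. One of $D_1,D_2$ is anticomplete to it, and therefore lies in a lobe. This proves Claim~\ref{claim:rest}.
\end{subproof}

Apply Lemma~\ref{lem:nguyen} to $F'$, noting that $\delta\cdot\chi(F')\ge\eta T\ge p$. An anticomplete pair is excluded by Claim~\ref{claim:rest}, and a complete pair by assumption. This proves Lemma~\ref{lem:reduce}.
\end{proof}

\subsection{Complete pairs in colourful graphs}
We build $A$ greedily, adding a set whenever passing to its common neighbourhood costs little compared with its chromatic number. If the process stops, then all nonneighbourhoods have high chromatic number. We shall see that their modules of intermediate chromatic number contribute little to this, and that what remains of them would yield too large a clique. Here is Lemma~\ref{lem:dense} again.

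\begin{lemma}\label{lem:dense2}
Let $p,w\ge2$ be integers, and let $F$ be a $\frac1{16}$-colourful $P_5$-free graph with $\omega(F)\le w$ and $\chi(F)\ge2^{16}\max(pw,p^{3/2}w^{2/3})$. Then $F$ has a complete pair $(A,B)$ with $\chi(A)\ge p$ and $\chi(B)\ge\chi(F)/8$.
\end{lemma}
\begin{proof}
Suppose that there is no such pair. Put
\[T:=\chi(F),\qquad r_0:=\frac{T}{100pw},\qquad W:=\frac{T}{4p}=25wr_0.\]
Theorem~\ref{thm:quad} and the hypothesis give
\begin{equation}\label{eq:param}
p\le w,\qquad r_0\ge600,\qquad r_0^6w^2\ge12p^3.
\end{equation}
Call a set {\em light} if its chromatic number is less than $p$, and {\em heavy} otherwise.

Consider the triples $(A,J,r)$ in which $J$ is an induced subgraph of $F$, the set $A$ is light and complete to $V(J)$, $r\in\{r_0,2r_0,4r_0,\ldots\}$, and:
\begin{itemize}
\item $\chi(J)\ge T-W\chi(A)-\frac{r_0}{4r}T$; and
\item $\chi(M(v)\cap V(J))\le25wr$ for all $v\in V(J)$.
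\end{itemize}
The triple $(\emptyset,F,r)$ qualifies when $r$ is large. Choose one with $r$ minimum and, subject to that, with $\chi(A)$ maximum. From now on we work in $J$. We have $\chi(J)\ge T/2$, and $\chi(\{v\}\cup M(v))\le T/16$ for every vertex $v$. Let $S(X)$ denote the set of vertices mixed on $X$. Then
\begin{equation}\label{eq:costly}
\chi(X\cup M(X)\cup S(X))>W\chi(X)\qquad\text{for every nonempty light set }X.
\end{equation}
Indeed, otherwise the vertices complete to $X$ induce a graph $J'$ with $\chi(J')\ge\chi(J)-W\chi(X)\ge T/4$. Then $A\cup X$ is light by our supposition, and $(A\cup X,J',r)$ contradicts the choice of $A$.

Taking $X$ to be a single vertex shows that $r>r_0$. So $r=2s$ with $s\ge r_0$, and $\chi(M(v))\le50ws$ for all $v$. Let
\[Z:=\{v\in V(J):\chi(M(v))>25ws\}.\]
We shall prove that $\chi(Z)\le16pw/s$. As this is at most $\frac{r_0}{8s}T$, the triple $(A,J\setminus Z,s)$ will then contradict the choice of $r$.

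\begin{claim}\label{claim:mixed}
Let $D,D'$ be disjoint connected strong modules of $M(v)$. Then $S(D)$ and $S(D')$ are disjoint subsets of $N(v)$. If $D,D'$ are anticomplete, then $S(D)$ is complete to $S(D')$.
\end{claim}
\begin{subproof}
Both sets lie in $N(v)$ since $D,D'$ are modules of $M(v)$. Suppose that $u$ lies in both. By Lemma~\ref{lem:basic}(i), $D$ is complete to $D'$, so one component of $M(u)\cap M(v)$ meets both. This component is a module of $M(v)$ and hence contains $D$, although $u$ has a neighbour in $D$.

Now let $D,D'$ be anticomplete, and suppose that $y\in S(D)$ and $y'\in S(D')$ are nonadjacent. By Lemma~\ref{lem:basic}(ii), each component of $M(v)\cap M(y)$ is a module of $M(y)$, so none contains $D'$. Thus $y$ is complete to $D'$, and similarly $y'$ is complete to $D$. For $x\in D\setminus N(y)$ and $x'\in D'\setminus N(y')$, the path $x\text-y'\text-v\text-y\text-x'$ is induced, a contradiction.
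\end{subproof}

\begin{claim}\label{claim:heavy}
No two heavy sets are anticomplete. For each vertex $v$, the heavy strong modules of $M(v)$ form a chain under inclusion.
\end{claim}
\begin{subproof}
Otherwise there are disjoint heavy sets $D,D'$ that are anticomplete or are strong modules of $M(v)$. Passing to components, we may assume that both are connected; then no vertex is mixed on both. Take $x\in D$ and $x'\in D'$. The common neighbours of $x,x'$ (and of $v$, in the second case) lie outside $D\cup D'$ and have chromatic number at least $T/4$. Each is complete to $D$ or to $D'$, which gives the excluded pair.
\end{subproof}

\begin{claim}\label{claim:noise}
Let $D$ be a light connected set with $\chi(D)\ge s$. Then $\chi(S(D))\ge W\chi(D)/2$. If $D$ is also anticonnected, then $M(D)$ is light.
\end{claim}
\begin{subproof}
We have $\chi(D\cup M(D))=\max(\chi(D),\chi(M(D)))\le50ws\le W\chi(D)/2$. So \eqref{eq:costly} gives the first assertion, and in particular $\chi(S(D))\ge2p$.

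Suppose that $D$ is anticonnected and $M(D)$ has a heavy component $U$. No vertex of $S(D)$ is mixed on $U$, and those anticomplete to $U$ form a light set by Claim~\ref{claim:heavy}. So the set $A'$ of vertices of $S(D)$ complete to $U$ is heavy. The vertices with neighbours in both $D$ and $U$ have chromatic number at least $3T/8$, while those complete to $U$ have chromatic number less than $T/8$. By Lemma~\ref{lem:basic}(i), the set $B'$ of vertices mixed on $U$ and complete to $D$ therefore has $\chi(B')\ge T/4$.

By our supposition, some $y\in A'$ and $y'\in B'$ are nonadjacent. As $D$ is anticonnected, there are nonadjacent $x\in D\setminus N(y)$ and $x'\in D\cap N(y)$. For $z\in U\setminus N(y')$, the path $x\text-y'\text-x'\text-y\text-z$ is induced. This contradiction proves Claim~\ref{claim:noise}.
\end{subproof}

\begin{claim}\label{claim:count}
Let $\ell\ge s$ and $0<\mu\le50ws$. Let $\mac D$ be a family of disjoint light connected strong modules of $M(v)$, such that $\chi(D)>\ell$ and $\chi(M(D))\le\mu$ for all $D\in\mac D$. Then
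\[\chi\Bigl(\bigcup\mac D\Bigr)\le3p+\frac{12p^2\mu}{wr_0\ell^2}.\]
\end{claim}
\begin{subproof}
We may assume that $\mac D\ne\emptyset$, so $\ell<p$. Let $n:=\lfloor T/(8\mu)\rfloor$. Since $T/(8\mu)\ge pr_0/(4s)\ge8p/\ell$, we have $n\ge T/(16\mu)\ge\lceil3p/\ell\rceil$.

Consider a subfamily with at most $n$ members. The vertices of $N(v)$ with a neighbour in each member have chromatic number at least $T/2-T/16-n\mu\ge T/4$. By Claim~\ref{claim:mixed}, each of them is complete to all but at most one member. If the union of the subfamily had chromatic number at least $3p$, then, its members being light, we could divide it into two subfamilies with heavy unions. One of these unions would give the excluded pair. So any $n$ or fewer members have a union with chromatic number less than $3p$. In particular, fewer than $3p/\ell$ members can be pairwise complete.

By Claim~\ref{claim:mixed}, the members $D$ for which $S(D)$ meets a given stable set are pairwise complete. Summing over the classes of an optimal colouring of $J$, and using Claim~\ref{claim:noise}, we get
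\[|\mac D|\cdot\frac{W\ell}{2}\le\sum_{D\in\mac D}\chi(S(D))\le\frac{3p}{\ell}\,T.\]
Thus $|\mac D|\le24p^2/\ell^2$, and $\chi(\bigcup\mac D)\le3p(1+|\mac D|/n)\le3p+1152p^3\mu/(T\ell^2)$. Since $T=100pwr_0$, this proves Claim~\ref{claim:count}.
\end{subproof}

Fix $v\in Z$; then $M(v)$ is heavy. The {\em atoms} of $v$ are the maximal light solid modules of $M(v)$, and the {\em pieces} of $v$ are the maximal light strong modules of $M(v)$. Both families partition $M(v)$. Each piece is a union of atoms, and has a heavy parent in the tree of strong modules. By Theorem~\ref{thm:quad},
\begin{equation}\label{eq:ratio}
\chi(X)\le\min(s^2,\omega(X)^2)\le s\cdot\omega(X)\qquad\text{whenever }\chi(X)\le s^2.
\end{equation}
Obtain $Y_v$ from $M(v)$ by deleting, in turn:
\begin{itemize}
\item every atom with chromatic number greater than $s^2$;
\item every light connected strong module of $M(v)$ with chromatic number greater than $s\sqrt w$;
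\item every piece whose parent is series.
\end{itemize}

\begin{claim}\label{claim:Y}
$\chi(Y_v)>16ws$.
\end{claim}
\begin{subproof}
For the first deletion, apply Claim~\ref{claim:count} with $\ell=s^2$ and $\mu=p$, as Claim~\ref{claim:noise} permits. By \eqref{eq:param}, the loss is at most $3p+12p^3/(wr_0s^4)\le4ws$. For the second, apply Claim~\ref{claim:count} to the maximal modules concerned, with $\ell=s\sqrt w$ and $\mu=50ws$. The loss is at most $3p+600p^2/(wr_0s)\le4ws$.

The pieces in the third deletion are pairwise complete, because their parents form a chain. By Lemma~\ref{lem:quotient} the atoms in any one piece have a $P_4$-free quotient, and hence so do the atoms in all these pieces together. Every $P_4$-free graph is built from single vertices by disjoint unions and complete joins, and both operations preserve the inequality $\chi\le s\cdot\omega$. By \eqref{eq:ratio}, the third loss is therefore at most $ws$. This proves Claim~\ref{claim:Y}.
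\end{subproof}

For any vertex $u$, let $P_u$ be the smallest heavy strong module of $M(u)$ that is not series, and put $P_u:=\emptyset$ if there is none. For $v\in Z$ we have $P_v\ne\emptyset$, since $Y_v\ne\emptyset$.

\begin{claim}\label{claim:near}
Let $v\in Z$ and $u\in N(v)$, with $P_u\ne P_v$. Then each component of $M(u)\cap M(v)$ that meets $Y_v$ lies in a piece of $v$, and $\chi(Y_v\setminus N(u))\le s\sqrt w$.
\end{claim}
\begin{subproof}
Such a component $C$ is a module of both $M(u)$ and $M(v)$. It meets a piece whose parent $P$ is parallel or solid. Suppose that $C$ is not contained in this piece. Being a connected module, $C$ then contains $P$, and so contains $P_v$. If $P_v\ne C$, then $P_v$ is strong in $C$ and hence in $M(u)$. If $P_v=C$, then $P_v$ is solid and again strong in $M(u)$. The strong modules properly contained in $P_v$ are the same in $M(u)$ as in $M(v)$. Hence $P_u=P_v$, a contradiction.

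So $C$ lies in a component of a piece. That component is a light connected strong module meeting $Y_v$, and so $\chi(C)\le s\sqrt w$. The sets $C$ are pairwise anticomplete and cover $Y_v\setminus N(u)$. This proves Claim~\ref{claim:near}.
\end{subproof}

\begin{claim}\label{claim:clique}
If $v_1,\ldots,v_m\in Z$ are pairwise adjacent and $P_{v_1},\ldots,P_{v_m}$ are distinct, then $m\le4\sqrt{w/s}$.
\end{claim}
\begin{subproof}
Suppose not; we may assume that $m=\lfloor4\sqrt{w/s}\rfloor+1\le2\sqrt w$. Let $Y_i'$ be the set of vertices of $Y_{v_i}$ adjacent to every $v_j$ with $j\ne i$. These sets are disjoint, and $\chi(Y_i')>14ws$ by Claims~\ref{claim:Y} and~\ref{claim:near}.

Choose $E\subset\{1,\ldots,m\}$ uniformly at random, and let $Y_i$ be the set of $u\in Y_i'$ such that $P_u\ne P_{v_j}$ for all $j\in E\setminus\{i\}$. The two versions of $Y_i$ given by $E$ and by its complement cover $Y_i'$. So $\chi(Y_i)>7ws$ with probability at least $\frac12$, independently of whether $i\in E$. We may therefore fix $E$ so that $E':=\{i\in E:\chi(Y_i)>7ws\}$ has size at least $m/4$. Let $R$ be a maximum clique in $\bigcup_{i\in E'}Y_i$. Since $|R|\le w$ and $|E'|>\sqrt{w/s}$, there is $i\in E'$ with
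\[d:=|R\cap Y_i|<\sqrt{ws}.\]

Each $u\in R\setminus Y_i$ is adjacent to $v_i$ and has $P_u\ne P_{v_i}$. Let $\mac C_u$ be the family of components of $M(u)\cap M(v_i)$ that meet $Y_i$; by Claim~\ref{claim:near} these are light modules of $M(v_i)$. Give each atom $X$ of $v_i$ the weight $a(X):=\omega(X\cap Y_i)$ and the list
\[L(X):=\Bigl\{u\in R\setminus Y_i:\ X\text{ meets }\textstyle\bigcup\mac C_u\Bigr\}.\]
By Lemma~\ref{lem:quotient}, the quotient on the atoms satisfies the first hypothesis of Lemma~\ref{lem:hall}. For the second, take pairwise complete atoms $X$, and let $R'$ be the union of maximum cliques of the sets $X\cap Y_i$. A vertex of $R\setminus Y_i$ that is in none of their lists is complete to $R'$. So $|R'|\le d+|\bigcup L(X)|$ by the maximality of $R$, as required.

Let $I(X)$ be the sets given by Lemma~\ref{lem:hall}, and reserve $\lceil2s\rceil\le3s$ colours for each $u\in R\setminus Y_i$. If $|I(X)|\ge a(X)/2$, then by \eqref{eq:ratio} we can colour $X\cap Y_i$ with the colours reserved for $I(X)$. Together these colourings are proper and use at most $3ws$ colours. For every other atom, the residual weight is more than $a(X)/2$. So the uncoloured part of $Y_i$ has clique number at most $2d$, and Theorem~\ref{thm:quad} gives $\chi(Y_i)\le3ws+4d^2<7ws$. This contradiction proves Claim~\ref{claim:clique}.
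\end{subproof}

Group the vertices $v\in Z$ according to $P_v$. Each group is anticomplete to a heavy set, and so is light by Claim~\ref{claim:heavy}. Hence $Z$ can be partitioned into fewer than $p$ sets, each meeting every group in a stable set. By Claim~\ref{claim:clique}, each of these sets has clique number at most $4\sqrt{w/s}$. Theorem~\ref{thm:quad} now gives $\chi(Z)\le16pw/s$, as required. This proves Lemma~\ref{lem:dense2}.
\end{proof}

The hypothesis $\chi(F)\ge2^{16}p^{3/2}w^{2/3}$ was needed only for the first deletion in Claim~\ref{claim:Y}. If the atoms deleted there could be shown to have a union with chromatic number $O(ws)$ without that hypothesis, Conjecture~\ref{conj} would follow.

\end{document}
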